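\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Endomorphism algebras in positive characteristic]
{Endomorphism algebras of abelian varieties in all positive characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $g$
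be a positive integer. We are going to determine all the algebras
\[
\End^0(A)=\End(A)\otimes\Q
\]
that come from abelian varieties $A$ of dimension $g$ over $k$. We will also
determine which Newton polygons can accompany each algebra. No restriction is
placed on $p$ or $g$.

In characteristic $0$ the corresponding problem was solved by Albert \cite{A}
and Shimura \cite{Sh}. In characteristic $p$ there are necessary divisibility
conditions, tabulated by Mumford \cite[\S 21]{Mu}, but they are not
sufficient. The problem of finding the exact list, for given $p$ and $g$, is
raised by Oort \cite{O88,O08}. For $k=\bar\F_p$ it is answered by Honda--Tate
theory \cite{T}. Over larger fields every division algebra with a positive
involution is known to occur in \emph{some} dimension, by work of Gerritzen
\cite{Ge} and Oort--van der Put \cite{OP}. The closest earlier work for fixed
dimension is \cite{O88}, which treats a number of special cases and exhibits
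phenomena that have no counterpart in characteristic $0$. See also \cite{Yu}
for surfaces with quaternionic multiplication. I know of no earlier answer for
general $g$.

The difficulty is that $A$ has no rational homology group. When the dimension
of a division algebra $D$ does not divide $2g$, no $g$-dimensional abelian
variety in characteristic $0$ carries an action of $D$, and so there is no
family that one could reduce modulo $p$.

Our substitute is Honda--Tate theory, stated in the language of Kottwitz's
paper \cite{K}. There $H^1(F,G)$ is
enlarged to a set $B(F,G)$ whose elements have Newton points, and global
elements are built from local ones on a maximal torus chosen to suit finitely
many places. Underlying the theory is a Galois gerb whose characters form
groups $\Br^*(F)$. An element of $\Br^*(F)$ is a Brauer class together with
rational lifts of its local invariants, the lifts having sum zero. For an
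abelian variety over $\bar\F_p$ the lifts at $p$ record the slopes.

The existence proof has two parts. First we choose a maximal torus, in the form
of an extension $E$ of the center of $D$, over which the class of $D$ lifts to
an element of $\Br^*(E)$ having the desired slopes. This gives one abelian
variety over $\bar\F_p$ with an action of $D$. It has too many endomorphisms,
and in the second part we remove the unwanted ones by taking the Zariski
closure of a suitable sequence of isogenous abelian varieties.

Both parts have antecedents. The link between Weil numbers and Galois gerbs is
due to Langlands and Rapoport \cite{LR}; see \cite[\S 9]{Sc} for its
formulation in terms of Kottwitz's gerb. Lenstra and Oort \cite{LO} used CM
fields with prescribed completions to obtain simple abelian varieties with a
given Newton polygon. The second part is an elementary relative of Chai's
theorem \cite{Ch} that closures of Hecke orbits have large monodromy.

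\subsection{Albert algebras}
An \emph{Albert algebra} is a finite dimensional division algebra $D$ over $\Q$
that admits a positive involution. We write $K$ for its center, $K_0$ for the
largest totally real subfield of $K$, and we put
\[
e=[K:\Q],\qquad d^2=[D:K].
\]
For a finite place $v$ of $K$ we write $i_v\in\Q/\Z$ for the invariant of $D$
at $v$, and $\bar v$ for the complex conjugate place. When $v\mid p$ we put
$n_v=[K_v:\Q_p]$.

There are four types \cite[\S 21]{Mu}. In the first three $K=K_0$, and $D$ is
$K$ (type I), a totally indefinite quaternion algebra (type II), or a totally
definite quaternion algebra (type III). In type IV the field $K$ is CM, we have
$i_v+i_{\bar v}=0$ for all $v$, and $i_v=0$ when $v=\bar v$.

If $A$ is simple, then $D=\End^0(A)$ is an Albert algebra, and
\[
m=\frac{2\dim A}{de}
\]
is an integer. In characteristic $0$ it is divisible by $d$. In characteristic
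$p$ the case $m=1$ is classical, and it is the only case that occurs over
$\bar\F_p$. We review it in Proposition \ref{prop.rank1}. Here is the answer in
all other cases. We write $H_p$ for the quaternion algebra over $\Q$ ramified
at $p$ and $\infty$.

\begin{theorem}\label{thm.list}
Assume that $k$ is not algebraic over $\F_p$. Let $D$ be an Albert algebra and
let $m\ge2$ be an integer. There exists an abelian variety $A$ over $k$ with
$\End^0(A)\simeq D$ and $2\dim A=mde$ if and only if the condition listed below
for the type of $D$ holds.
\begin{itemize}
\item[I.] $m$ is even.
\item[II.] $m$ is even. If $m=2$, some $v\mid p$ has $n_v>1$ or $i_v=0$.
\item[III.] Either $m$ is even and $m\ge4$, or $m$ is odd and
$D\simeq K\otimes H_p$. If $m=3$, some $v\mid p$ has $n_v>1$.
\item[IV.] $mi_v=0$ for all finite $v\nmid p$. If $m=2$, we are in none of the
following situations:
\begin{enumerate}
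\item $e=2$;
\item $v=\bar v$ for all $v\mid p$;
\item $n_v=1$ and $i_v\ne0$ for all $v\mid p$;
\item $e=4$, there are exactly two places above $p$, and $i_v=1/2$ at both.
\end{enumerate}
\end{itemize}
\end{theorem}

For example, an algebra of type IV that is split away from $p$ occurs for every
$m\ge3$, however large its index may be. A definite quaternion algebra over
$\Q$ other than $H_p$ occurs precisely in the even dimensions $g\ge4$, while
$H_p$ occurs in all dimensions except $2$ and $3$.

\subsection{Slope data}
Theorem \ref{thm.list} will be deduced from a finer result. Suppose that $D$
acts on $A$ up to isogeny. Then $A[p^\infty]$ is isogenous to a product of
$p$-divisible groups $A[v^\infty]$, one for each $v\mid p$. For
$s\in\Q\cap[0,1]$ we put
\begin{equation}\label{eq.h}
h_v(s)=\frac{1}{dn_v}\cdot
\bigl(\text{height of the part of $A[v^\infty]$ having slope $s$}\bigr).
\end{equation}

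\begin{definition}
A \emph{slope datum of rank $m$} for $D$ is a family $h=(h_v)_{v\mid p}$ of
functions $h_v:\Q\cap[0,1]\to\Z_{\ge0}$ such that, for all $v$ and $s$,
\begin{itemize}
\item[(S1)] $\sum_s h_v(s)=m$,
\item[(S2)] $h_{\bar v}(s)=h_v(1-s)$,
\item[(S3)] $h_v(s)(n_vs-i_v)=0$ in $\Q/\Z$.
\end{itemize}
We say that $A$ \emph{realizes} $(D,h)$ if there is an isomorphism
$D\simeq\End^0(A)$ for which \eqref{eq.h} holds.
\end{definition}

Every simple abelian variety realizes a slope datum (Lemma \ref{lem.local}).

\begin{theorem}\label{thm.main}
Assume that $k$ is not algebraic over $\F_p$. Let $h$ be a slope datum of rank
$m\ge2$ for an Albert algebra $D$. Then $(D,h)$ is realized over $k$ if and
only if the following four conditions hold.
\begin{itemize}
\item[(a)] $mi_v=0$ for all finite $v\nmid p$.
\item[(b)] In types I and II, $m$ is even. In type III, $m\ne2$.
\item[(c)] For some $v\mid p$ the support of $h_v$ has more than one element.
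\item[(d)] In type IV with $m=2$, we have $\sum_s sh_v(s)\ne1$ for some
$v\mid p$.
\end{itemize}
When they hold, infinitely many isogeny classes over $k$ realize $(D,h)$.
\end{theorem}

Together with Proposition \ref{prop.rank1} and Poincar\'e reducibility, this
disposes of non-simple abelian varieties as well.

\begin{corollary}
Let $D_1,\dots,D_a$ be Albert algebras. The algebra $\prod_jM_{r_j}(D_j)$
occurs in dimension $g$ over $k$ if and only if there are slope data $h_j$ for
$D_j$, of ranks $m_j$, such that each $(D_j,h_j)$ is realized over $k$, the
pairs of rank $1$ among them are pairwise non-isomorphic, and
$\sum_jr_jm_jd_je_j=2g$.
\end{corollary}

\subsection{Comments on notation}
The slope of an isoclinic $p$-divisible group is its dimension divided by its
height. Over $k$, such a group of slope $s$ and height $H$ has as its
endomorphism algebra the central simple $\Q_p$-algebra of degree $H$ and
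invariant $s$. The letters $u$, $v$, $w$ usually denote places of $K_0$, $K$,
$E$ respectively, and $\ell$ is a prime different from $p$. Homomorphisms of
algebras preserve $1$.

\section{The group $\Br^*(F)$ and abelian varieties over $\bar\F_p$}

\subsection{Review of $\Br^*(F)$}
We recall what we need from \cite[\S 10.6]{K}. For a number field $F$, the
group $\Br^*(F)$ consists of the finitely supported families $x=(x_w)$, indexed
by the places of $F$, such that $\sum_wx_w=0$ and $x_w$ lies in $\Q$,
$\frac12\Z$ or $\Z$ according as $w$ is finite, real or complex. Reduction
modulo $\Z$ gives a surjection $\Br^*(F)\to\Br(F)$.

An embedding $F\to F'$ induces an injection $\Br^*(F)\to\Br^*(F')$, given by
$x_{w'}=[F'_{w'}:F_w]x_w$ for $w'\mid w$. The colimit $X$ of these groups over
all number fields in $\bar\Q$ is the character group of the band of Kottwitz's
gerb for $\Q$, and
\begin{equation}\label{eq.inv}
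\Br^*(F)=X^{\Gal(\bar\Q/F)}.
\end{equation}
We call $x\in\Br^*(F)$ \emph{primitive} if the elements $\omega(x)\in X$, for
$\omega\in\Hom(F,\bar\Q)$, are distinct. By \eqref{eq.inv} this means that $x$
does not come from a proper subfield.

\subsection{Elements of Weil type}
Let $t\in\Br^*(\Q)$ have components $1$ at $p$, $-1$ at $\infty$, and $0$
elsewhere. Suppose that $F$ is CM or totally real. Given numbers
$s_w\in\Q\cap[0,1]$ for $w\mid p$, with $s_w+s_{\bar w}=1$, put
\[
x_w=\begin{cases}
[F_w:\Q_p]\,s_w&\text{if $w\mid p$,}\\
-[F_w:\mathbb R]/2&\text{if $w\mid\infty$,}\\
0&\text{otherwise.}
\end{cases}
\]
Then $x\in\Br^*(F)$ and $x+\bar x=t$. We say that $x$ is the element of
\emph{Weil type} with slopes $s_w$. In this language the theorem of Honda and
Tate reads as follows.

\begin{proposition}\label{prop.HT}
Isogeny classes of simple abelian varieties $B$ over $\bar\F_p$ correspond
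bijectively to isomorphism classes of pairs $(F,x)$, with $x\in\Br^*(F)$
primitive and of Weil type. The algebra $\End^0(B)$ is the central division
algebra over $F$ whose class is the image of $x$. If $\delta$ is its index,
then $2\dim B=\delta[F:\Q]$, and $B[w^\infty]$ is isoclinic of slope $s_w$ and
height $\delta[F_w:\Q_p]$.
\end{proposition}

\begin{proof}
A Weil $q$-number $\pi\in F$ gives an element $x(\pi)$ of Weil type, with
components $-\log_q\|\pi\|_w$, where $\|\cdot\|_w$ is the normalized absolute
value. It is unchanged when $(\pi,q)$ is replaced by $(\pi^N,q^N)$. By
Kronecker's theorem, two Weil $q$-numbers give the same element if and only if
their ratio is a root of unity. In particular $x(\pi)$ is primitive if and only
if $F=\Q(\pi^N)$ for all $N\ge1$.

Every $x$ of Weil type arises in this way. Indeed, for sufficiently divisible
$N$ there is a principal ideal $(\alpha)$ of $\mathcal O_F$, supported above
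$p$, with $w(\alpha)=Ns_w\,w(p)$ for all $w\mid p$. Then
$\alpha\bar\alpha=p^N\epsilon$ for a totally real unit $\epsilon$, and we take
$\pi=\alpha^2/\epsilon$ and $q=p^{2N}$. The proposition is now obtained from
\cite[Th\'eor\`eme 1]{T} by passing to the limit over $q$.
\end{proof}

\subsection{Slope data of rank $1$}
A slope datum of rank $1$ singles out one slope $s_v$ for each $v\mid p$, and
so it determines an element $x\in\Br^*(K)$ of Weil type.

\begin{proposition}\label{prop.rank1}
A pair $(D,h)$ of rank $1$ is realized over $k$ if and only if $x$ is primitive
and maps to the class of $D$. It is then realized by exactly one isogeny class.
Over $\bar\F_p$ no pair of larger rank is realized.
\end{proposition}

\begin{proof}
When $m=1$, the algebra $\End^0(A)$ contains a field of degree $2\dim A$. By a
theorem of Grothendieck \cite{O73}, $A$ is then isogenous to an abelian variety
defined over $\bar\F_p$. Now use Proposition \ref{prop.HT}.
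\end{proof}

\section{Necessity of the conditions}

\subsection{Goal of this section}
Let $A$ be an abelian variety over $k$ with $\End^0(A)=D$, and define $h$ by
\eqref{eq.h}. We will check that $h$ is a slope datum and, when $m\ge2$, that
it satisfies (a)--(d).

Here and later we use two standard theorems. The first says that the Newton
polygon of a $p$-divisible group over an irreducible variety in characteristic
$p$ is constant on a dense open subset \cite[\S 2.3]{Ka}. The second is due to
Zarhin and Mori (see \cite[Ch.~XII]{MB} and \cite{Z}): for an abelian variety
$B$ over a finitely generated field $L$ of characteristic $p$,
\begin{equation}\label{eq.ZM}
\End_L(B)\otimes\Q_\ell=\End_{\Gal(L^{\mathrm{sep}}/L)}(V_\ell B).
\end{equation}

\subsection{Local conditions}

\begin{lemma}\label{lem.local}
The family $h$ is a slope datum of rank $m$, and {\rm(a)} holds.
\end{lemma}

\begin{proof}
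An element of $K$ has the same rational characteristic polynomial on the Tate
modules and on the Dieudonn\'e module of $A$. It follows that $V_\ell A$ is
free of rank $md$ over $K\otimes\Q_\ell$, and that $A[v^\infty]$ has height
$mdn_v$ for $v\mid p$. This gives (S1). If $v\nmid p$ and $i_v$ has order
$\delta$, the simple $D_v$-module has dimension $d\delta$ over $K_v$. Therefore
$\delta\mid m$, which is (a).

A Rosati involution induces complex conjugation on $K$. So $A[\bar v^\infty]$
is isogenous to the dual of $A[v^\infty]$, and (S2) follows.

Finally, suppose that $h_v(s)\ne0$. The endomorphism algebra of the slope $s$
part of $A[v^\infty]$ has degree $dn_vh_v(s)$ and invariant $s$ over $\Q_p$.
The centralizer of $K_v$ in it has degree $dh_v(s)$ and invariant $n_vs$ over
$K_v$. So the centralizer of $D_v$ has degree $h_v(s)$ and invariant
$n_vs-i_v$. Thus $h_v(s)$ is an integer, and it kills $n_vs-i_v$.
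\end{proof}

\begin{lemma}\label{lem.odd}
Suppose that $D$ is of type III and has a slope datum of odd rank $m$ for which
{\rm(a)} holds. Then $h_v(1/2)$ is odd and $i_v=n_v/2$ for all $v\mid p$, and
$D\simeq K\otimes H_p$.
\end{lemma}

\begin{proof}
By (S1) and (S2) the number $h_v(1/2)$ is odd. So $n_v/2-i_v$ is killed both by
$2$ and by an odd number. The same is true of $i_v$ for finite $v\nmid p$.
Hence $D$ and $K\otimes H_p$ have the same invariants at all places.
\end{proof}

\subsection{Conditions coming from Frobenius elements}

\begin{lemma}
If $m\ge2$, then {\rm(b)}, {\rm(c)} and {\rm(d)} hold.
\end{lemma}

\begin{proof}
After an isogeny we may assume that $\mathcal O_K$ acts on $A$. Spread $A$ out,
with all its endomorphisms, to an abelian scheme $\mathcal A$ over a smooth
connected variety $U$ over a finite field. Shrinking $U$, we may assume that
\eqref{eq.h} gives the same family $h$ for all geometric fibers. Let $G$ be the
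Zariski closure of the image of $\pi_1(U)$ in $GL(V_\ell A)$. Passing to a
finite \'etale cover, we may assume that $G$ is connected.

By \eqref{eq.ZM} the commutant of $G$ is $D\otimes\Q_\ell$. Therefore
\[
V_\ell A\otimes\bar\Q_\ell=\bigoplus_{\tau:K\to\bar\Q_\ell}
\sigma_\tau\otimes\bar\Q_\ell^{\,d},
\]
where the $\sigma_\tau$ are pairwise non-isomorphic $m$-dimensional
representations of $G$, each having only scalar endomorphisms. A polarization
gives $\sigma_{\bar\tau}\simeq\sigma_\tau^\vee\otimes\chi$, with $\chi$ the
multiplier character of $G$.

The Rosati involution on $D$ is orthogonal in types I and II, and symplectic in
type III. So the resulting form on $\sigma_\tau$ is alternating in types I and
II, whence $m$ is even. In type III it is symmetric. The identity component of
$GO_2$ is a torus, whose commutant does not consist of scalars, so $m\ne2$.
This proves (b).

Now let $y$ be a closed point of $U$, with residue field $\F_q$, and let $\pi$
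be the Frobenius endomorphism of $\mathcal A_y$. Fix $\tau$ and extend it to
$\bar K$. The algebra $K[\pi]$ is a product of fields, and its completions act
faithfully on the Tate and Dieudonn\'e modules. So the set of eigenvalues
$\alpha_1,\dots,\alpha_m$ of $\pi$ on $\sigma_\tau$ is the set of images of
$\pi$ under the $K$-homomorphisms $K[\pi]\to\bar K$. Moreover, for any
valuation $w$ of $\bar K$ above $v\mid p$,
\begin{equation}\label{eq.supp}
\{w(\alpha_1)/w(q),\dots,w(\alpha_m)/w(q)\}=\text{the support of }h_v.
\end{equation}
The $\alpha_j$ are units away from $p$, have all complex absolute values equal
to $\sqrt q$, and have degree at most $me$ over $\Q$.

Suppose that (c) fails. By \eqref{eq.supp} and Kronecker's theorem, every ratio
$\alpha_i/\alpha_j$ is a root of unity. Its order divides an integer $N$ that
is independent of $y$. So $\pi^N$ is a scalar on $\sigma_\tau$. By Chebotarev's
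theorem the same is true of $\gamma^N$ for all $\gamma\in G$. Since $G$ is
connected, the $N$-th powers are dense in it. Thus $G$ acts on $\sigma_\tau$ by
scalars, contradicting $m\ge2$.

Suppose that (d) fails. Then $m=2$ and each $h_v$ has support of the form
$\{s,1-s\}$. By \eqref{eq.supp}, $\alpha_1\alpha_2/q$ is a root of unity of
bounded order. Using Chebotarev's theorem and the connectedness of $G$ once
more, we find that $\det\sigma_\tau=\chi$. Therefore
$\sigma_\tau\simeq\sigma_\tau^\vee\otimes\chi\simeq\sigma_{\bar\tau}$. This is
impossible, since $\tau\ne\bar\tau$ in type IV.
\end{proof}

\section{Lifting the class of $D$ to $\Br^*(E)$}\label{sec.torus}

\subsection{Assumptions and notation}
In this section and the next two, $h$ is a slope datum of rank $m\ge2$
satisfying (a)--(d). We refer to type III with $m$ odd as the \emph{odd case}.
In the odd case we put $m'=m-1$, and we define $h'$ by lowering each $h_v(1/2)$
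by $1$. Otherwise we put $m'=m$ and $h'=h$.

By Lemma \ref{lem.odd}, $h'$ is a slope datum of rank $m'$. It still satisfies
(c), because in the odd case any slope $s\ne1/2$ is accompanied by $1-s$. In
types I--III the numbers $m'=2r$ and $h'_v(1/2)$ are even.

\begin{proposition}\label{prop.lift}
There exist a CM field $E$ of degree $m'$ over $K$ and a primitive element
$x\in\Br^*(E)$ of Weil type such that
\begin{enumerate}
\item $x$ maps to the class of $D\otimes_KE$, and
\item for all $v\mid p$ and all $s$, the sum of the degrees $[E_w:K_v]$ over
the places $w\mid v$ with $s_w=s$ is equal to $h'_v(s)$.
\end{enumerate}
\end{proposition}

The proof occupies the next three subsections.

\subsection{Choice of $E$}
Let $L$ be a field containing $K_0$. By a \emph{model} over $L$ we mean a pair
of algebras $E_0\subset E$ of the following kind. In type IV, $E_0$ is an
\'etale $L$-algebra of degree $m$, and $E=E_0\otimes_{K_0}K$. In types I--III,
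$E_0$ is an \'etale $L$-algebra of degree $r$, and $E$ is a quadratic \'etale
$E_0$-algebra. In both cases $E$ has an involution with fixed algebra $E_0$.
Models are classified by conjugacy classes of continuous homomorphisms from
$\Gal(\bar L/L)$ to the Weyl group
\[
W=\begin{cases}S_m&\text{in type IV,}\\
(\Z/2\Z)^r\rtimes S_r&\text{in types I--III.}\end{cases}
\]

Given models $E_{0,u}\subset E_u$ over finitely many completions $K_{0,u}$,
there is a model over $K_0$ that induces all of them. To see this, use weak
approximation and Krasner's lemma on a defining polynomial for $E_{0,u}$. In
types I--III, then use weak approximation on an element whose square root
generates $E_u$. Much as in \cite[\S 15.3]{K}, we now prescribe
local models. Above $p$ we also attach a slope to each field factor of $E_u$.

\subsubsection{Infinite places}
We take $E_{0,u}$ to be a product of copies of $\mathbb R$, and $E_u$ a product
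of copies of $\mathbb C$.

\subsubsection{Finite places $u\nmid p$ below a place with $i_v\ne0$}
In type IV the place $u$ splits in $K$, and we take $E_{0,u}$ to be the
unramified field extension of degree $m$. In the other types $m$ is even by
(a), and we take $E_u$ to be the unramified field extension of degree $m$.

\subsubsection{Places $u\mid p$ below two places $v\ne\bar v$}
We take $E_{0,u}=\prod_sF_s$, where $s$ runs over the support of $h_v$ and
$F_s$ is the unramified extension of degree $h_v(s)$. The copy of $F_s$ in
$E_u$ lying above $v$ gets slope $s$, and the copy above $\bar v$ gets slope
$1-s$.

\subsubsection{Places $u\mid p$ below a place $v=\bar v$}
For each $s<1/2$ in the support of $h'_v$, let $F_s$ be the unramified
extension of $K_v$ of degree $h'_v(s)$. We include $F_s$ as a factor of
$E_{0,u}$, and $F_s\times F_s$ as the corresponding factor of $E_u$. (In type
IV this is what happens automatically, since $F_s$ contains $K_v$.) The two
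copies get slopes $s$ and $1-s$.

Put $b=h'_v(1/2)$. If $b>0$ we include further factors, all with slope $1/2$.
In type IV we include $K_{0,u}^{\,b}\subset K_v^{\,b}$. In types I--III we
include the unramified extensions of $K_v$ of degrees $b/2$ and $b$, in
$E_{0,u}$ and $E_u$ respectively.

\subsubsection{Auxiliary places}\label{sub.aux}
For each conjugacy class $c$ in $W$ choose a prime $\ell_c$ that splits
completely in $K$. We take these primes to be distinct, and to lie below none
of the places already used. At one place $u_c\mid\ell_c$ of $K_0$ we prescribe
the unramified model with Frobenius class $c$. At all other places above
$\ell_c$ we prescribe the split model.

\subsection{Definition of $x$}
Choose a model $E_0\subset E$ over $K_0$ with these localizations. Put
$\Omega=\Hom(E,\bar\Q)$. For an embedding $\rho$ of $K_0$, or $\tau$ of $K$,
write $\Omega_\rho$ or $\Omega_\tau$ for the set of elements of $\Omega$ that
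extend it. Let $\Gamma_\rho\subset\Gal(\bar\Q/\Q)$ be the subgroup that fixes
every embedding of $K$ and every element of $\Omega$ outside $\Omega_\rho$. It
acts on $\Omega_\rho$ through a subgroup of $W$.

\begin{lemma}\label{lem.W}
The homomorphism $\Gamma_\rho\to W$ is surjective.
\end{lemma}

\begin{proof}
Choose a place of $\bar\Q$ that induces $u_c$ through $\rho$. Since $\ell_c$
splits completely in $K$, it induces places other than $u_c$ through the other
embeddings of $K_0$. By \ref{sub.aux}, a Frobenius element at this place lies
in $\Gamma_\rho$ and maps into $c$. So the image of $\Gamma_\rho$ meets every
conjugacy class, which no proper subgroup of a finite group can do.
\end{proof}

In particular $\Gamma_\rho$ is transitive on $\Omega_\tau$ whenever $\tau$
extends $\rho$. So $E$ is a field. It is CM by our choice at the infinite
places. The slopes attached above satisfy $s_w+s_{\bar w}=1$, and we let $x$ be
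the corresponding element of Weil type. Part (2) of Proposition
\ref{prop.lift} holds by construction.

For part (1) we need $x_w=[E_w:K_v]\,i_v$ in $\Q/\Z$ for each finite place
$w\mid v$. When $v\nmid p$, both sides vanish, by (a). When $v\mid p$, we need
\[
[E_w:K_v](n_vs_w-i_v)=0.
\]
For the factors $K_v$ of slope $1/2$ in type IV, this holds because $n_v$ is
even and $i_v=0$. For all other factors $[E_w:K_v]=h'_v(s_w)$, and it is (S3).

\subsection{Proof that $x$ is primitive}
Write $\omega\sim\omega'$ if $\omega(x)=\omega'(x)$. This equivalence relation
on $\Omega$ is stable under $\Gal(\bar\Q/\Q)$. We begin with two observations.
\begin{itemize}
\item[(i)] No $\Omega_\tau$ lies in a single equivalence class. Otherwise $x$
would come from $\Br^*(K)$, by \eqref{eq.inv}. Then $s_w$ would depend only on
the place of $K$ below $w$, contrary to (c).
\item[(ii)] We never have $\omega\sim\bar\omega$. Otherwise $2x=t$, so that all
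slopes would be $1/2$, again contrary to (c).
\end{itemize}

Suppose that $\omega\sim\omega'$ and $\omega'\ne\omega$. By (ii) we have
$\omega'\ne\bar\omega$. Let $\tau$ and $\rho$ be the restrictions of $\omega$
to $K$ and $K_0$. We will use Lemma \ref{lem.W} to reach a contradiction.

If $\omega'\notin\Omega_\rho$, then $\Gamma_\rho$ fixes $\omega'$ and is
transitive on $\Omega_\tau$. This contradicts (i). So
$\omega'\in\Omega_\rho$. In types I--III there is then an element of $W$ that
fixes $\omega$ and exchanges $\omega'$ with $\bar\omega'$. This contradicts
(ii).

There remains type IV. Since $S_m$ is doubly transitive, (i) shows that no two
distinct elements of $\Omega_\tau$ are equivalent. So $\omega'=\bar\omega''$
for some $\omega''\in\Omega_\tau$ different from $\omega$. If $m\ge3$, there is
a transposition that fixes $\omega''$ and moves $\omega$, and it produces two
distinct equivalent elements of $\Omega_\tau$. Therefore $m=2$, and
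$\Omega_\tau=\{\omega,\omega''\}$. The relation $\omega\sim\bar\omega''$ now
says that
\[
\omega(x)+\omega''(x)=t.
\]
At a place of $\bar\Q$ that induces $v\mid p$ through $\tau$, the slopes of the
two terms on the left are the two slopes of $h_v$, counted with multiplicity.
So $\sum_ssh_v(s)=1$ for every $v\mid p$, contrary to (d). This completes the
proof of Proposition \ref{prop.lift}.

\subsection{The abelian variety $A_0$}\label{sub.A0}
Let $B$ correspond to $(E,x)$ under Proposition \ref{prop.HT}, and let $\delta$
be the index of $\End^0(B)$. Then $\delta\mid d$, and $B^{d/\delta}$ has
endomorphism algebra $D\otimes_KE$. For the resulting action of $D$, formula
\eqref{eq.h} gives $h'$.

Outside the odd case we put $A_0=B^{d/\delta}$. In the odd case we put
$A_0=B^{d/\delta}\times S^e$, where $S$ is a supersingular elliptic curve and
$D\simeq K\otimes H_p$ acts on $S^e$ through an embedding $K\to M_e(\Q)$. Since
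$E\ne\Q$, we have $\Hom(B,S)=0$. In all cases we have obtained an abelian
variety $A_0$ over $\bar\F_p$, with an action of $D$, such that
\begin{itemize}
\item $2\dim A_0=mde$, and \eqref{eq.h} gives $h$,
\item the centralizer $C$ of $D$ in $\End^0(A_0)$ is an \'etale $K$-algebra of
degree $m$, namely $E\times K$ in the odd case and $E$ otherwise, and
\item there is a homomorphism $\End^0(A_0)\to D\otimes_KE$ extending the
inclusion of $D$.
\end{itemize}
After an isogeny we may assume that a maximal order $\mathcal O$ of $D$ acts on
$A_0$.

\section{A family with generic endomorphism algebra $D$}

\subsection{Goal of this section}
We are going to prove the following result.

\begin{proposition}\label{prop.family}
There exist a smooth irreducible variety $U$ over $\bar\F_p$ and an abelian
scheme $\mathcal A$ over $U$, with an action of $\mathcal O$, such that
\eqref{eq.h} gives $h$ for every geometric fiber, and the geometric generic
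fiber has endomorphism algebra $D$.
\end{proposition}

\subsection{A polarization}
Fix a positive involution $*$ on $D$. There is a polarization $\lambda$ of
$A_0$ whose Rosati involution $\dagger$ induces $*$ on $D$. This is well known
(see \cite[\S 9]{K92}), and here is the argument. Let $(b_j)$ be an orthogonal
basis of $D$ for the positive form $\Tr_{D/\Q}(ab^*)$, and put
$c_j=\Tr_{D/\Q}(b_jb_j^*)^{-1}$. Then
\[
\sum_jc_j\,b_ja\otimes b_j=\sum_jc_j\,b_j\otimes b_ja^*\qquad(a\in D).
\]
So for any polarization $\lambda'$ we may take $\lambda$ to be a suitable
positive multiple of $\sum_jc_j\,b_j^\vee\lambda'b_j$.

The involution $\dagger$ preserves $C$. Being positive, it acts on each factor
of $C$ by complex conjugation.

\subsection{A sequence of lattices}
Choose a prime $\ell\ne p$ that splits completely in $E$, and such that $D$ is
split at all places above $\ell$. Put $T=T_\ell A_0$ and $V=V_\ell A_0$. We
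extend $\dagger$ to $\End(V)$ using the Weil pairing.

\begin{lemma}\label{lem.xi}
There is a nilpotent element $\xi\in\End_D(V)$ such that $\xi^\dagger=-\xi$,
and such that every element of $C$ commuting with $\xi$ lies in $K$.
\end{lemma}

\begin{proof}
Fix a place $v\mid\ell$ of $K$, and let $V_v$ be the corresponding summand of
$V$. We may identify $\End_D(V_v)$ with $M_m(\Q_\ell)$ in such a way that
$C\otimes_KK_v$ becomes the algebra of diagonal matrices. An element of $C$
whose matrix is scalar lies in $K$. So it is enough to arrange that the only
diagonal matrices commuting with the $v$-component of $\xi$ are the scalars.

In type IV we have $v\ne\bar v$. We take $\xi=\xi_1-\xi_1^\dagger$, where
$\xi_1\in M_m(\Q_\ell)$ is a nilpotent Jordan block of size $m$. Notice that
$\xi_1^\dagger$ is supported on $V_{\bar v}$.

In types I--III the involution $\dagger$ preserves $M_m(\Q_\ell)$. It permutes
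the diagonal idempotents in pairs, apart from one that it fixes in the odd
case. Number them so that it exchanges $i$ and $m+1-i$. Then $\dagger$ carries
the matrix unit $\epsilon_{ij}$ to a multiple of $\epsilon_{m+1-j,m+1-i}$.
Consider the space of strictly upper triangular matrices $\xi$ with
$\xi^\dagger=-\xi$. For $i<j$ it contains
$\epsilon_{ij}-\epsilon_{ij}^\dagger$. So it contains a matrix $\xi$ whose
$(i,j)$ entry is nonzero whenever $i<j$ and $i+j\ne m+1$. If $m\ge3$, these
pairs are the edges of a connected graph on $\{1,\dots,m\}$, and $\xi$ has the
required property. If $m=2$, we are in type I or II, by (b). Then $\dagger$ is
the symplectic involution of $M_2(\Q_\ell)$, and we take $\xi=\epsilon_{12}$.
\end{proof}

For $j\ge1$ put $\gamma_j=\exp(\ell^{-j}\xi)$. It commutes with $D$ and
preserves the Weil pairing. Let $A_j$ be the abelian variety, equipped with an
$\ell$-power quasi-isogeny to $A_0$, whose Tate module is $\gamma_jT$. Then
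$\mathcal O$ acts on $A_j$, and $\lambda$ induces a polarization $\lambda_j$ of
$A_j$ having the same degree as $\lambda$. We identify $\End^0(A_j)$ with
$\End^0(A_0)$.

\begin{lemma}\label{lem.escape}
If $a\in C$ lies in $\End(A_j)$ for infinitely many $j$, then $a\in K$.
\end{lemma}

\begin{proof}
The function $z\mapsto\exp(-z\xi)\,a\exp(z\xi)$ is a polynomial with values in
$\End(V)$. It takes values in the bounded set $\End(T)$ at $z=\ell^{-j}$ for
infinitely many $j$, and so it is constant. Therefore $a$ commutes with $\xi$,
and Lemma \ref{lem.xi} applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop.family}}
We first check that the $A_j$, with their $\mathcal O$-actions, are fibers of a
single family over a scheme of finite type. Polarized abelian varieties of
fixed dimension and degree, with a sufficiently fine level structure prime to
$p$, have a fine moduli scheme of finite type \cite[Ch.~7]{GIT}. On the
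universal abelian scheme let $\mathcal L$ be the pullback of the Poincar\'e
bundle along the graph of the polarization. It is relatively ample. For
$b\in\mathcal O$, the graph of $b$ in $A_j\times A_j$ has Hilbert polynomial
$n\mapsto cn^{\dim A_0}$ with respect to $\mathcal L\boxtimes\mathcal L$, where
\[
c^2=\deg(2\lambda_j)\deg(1+b^\dagger b).
\]
This is independent of $j$. Using the corresponding Hilbert schemes for the
elements of a $\Z$-basis of $\mathcal O$, we obtain a scheme $Y$ of finite type
over $\bar\F_p$, an abelian scheme over $Y$ with an action of $\mathcal O$, and
points $y_j\in Y(\bar\F_p)$ with fibers $A_j$.

Let $Z$ be minimal among the closed subsets of $Y$ that contain $y_j$ for
infinitely many $j$. Then $Z$ is irreducible, and each nonempty open subset of
$Z$ contains $y_j$ for infinitely many $j$. Give $Z$ its reduced structure.
There is a smooth irreducible variety $U$, finite \'etale over a nonempty open
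subset of $Z$, such that the pullback $\mathcal A$ of our abelian scheme has
the following two properties. All endomorphisms of its geometric generic fiber
are defined over $U$, and \eqref{eq.h} gives the same family for all its
geometric fibers. For infinitely many $j$ the variety $A_j$ is a fiber of
$\mathcal A$. In particular that family is $h$.

Put $D'=\End^0(\mathcal A)$. It is a semisimple algebra containing $D$. Let
$C'$ be the centralizer of $D$ in $D'$. For infinitely many $j$, specialization
gives an injection $\End(\mathcal A)\to\End(A_j)$ compatible with $\mathcal O$,
and hence an injection $C'\to C$ of $K$-algebras. Since $C$ is \'etale, there
are only finitely many such injections, and so one of them occurs for
infinitely many $j$. By Lemma \ref{lem.escape} it carries
$C'\cap\End(\mathcal A)$ into $K$. We conclude that $C'=K$.

The center of $D'$ lies in $C'$, so $D'$ is simple. Therefore the composed map
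\[
D'\to\End^0(A_0)\to D\otimes_KE
\]
is injective (see subsection \ref{sub.A0}). It follows that $K$ is central in
$D'$. By the double centralizer theorem $D'=D\otimes_KC'=D$, and the
proposition is proved.

\section{End of the proof of Theorem \ref{thm.main}}

\subsection{Specialization}
The transcendence degree of $k$ may be smaller than $\dim U$. We get around
this with a well-known argument of Serre.

\begin{lemma}\label{lem.spec}
Let $\mathcal B$ be an abelian scheme over a smooth irreducible variety $U$
over $\bar\F_p$, and assume that $k$ is not algebraic over $\F_p$. Then there
is a point of $U(k)$ at which the fiber of $\mathcal B$ has the same
endomorphism algebra as the geometric generic fiber.
\end{lemma}

\begin{proof}
Descend $U$ and $\mathcal B$ to a finite field $\F_q$, and let
$L=\F_q(z)\subset k$ with $z$ transcendental. Let $\Pi$ be the image of
$\pi_1(U_L)$ in the automorphism group of the $\ell$-adic Tate module. It is a
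compact $\ell$-adic Lie group, so its Frattini subgroup $\Phi$ is open
\cite[\S 10.6]{Se}. Since $L$ is Hilbertian, $U_L$ has a closed point $y$ whose
decomposition group maps onto $\Pi/\Phi$, and therefore onto $\Pi$.

Apply \eqref{eq.ZM} at $y$ and at the generic point of $U_L$. After tensoring
with $\Q_\ell$, both geometric endomorphism algebras become the commutant of a
sufficiently small open subgroup of $\Pi$. So the injective specialization map
between them is bijective. Finally, the residue field of $y$ embeds in $k$ over
$L$.
\end{proof}

\subsection{Conclusion}
Proposition \ref{prop.family} and Lemma \ref{lem.spec} show that $(D,h)$ is
realized over $k$. It remains to produce infinitely many isogeny classes.

Let $a\ge2$, and let $\mathcal A_1,\dots,\mathcal A_a$ be the pullbacks of
$\mathcal A$ along the projections $U^a\to U$. Their geometric generic fibers
are pairwise non-isogenous. Indeed, an isogeny between two of them would spread
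out over a variety dominating $U\times U$. Fixing a general closed point in the
second factor, we would find that the geometric generic fiber of $\mathcal A$
is isogenous to an abelian variety defined over $\bar\F_p$. This is impossible,
since $m\ge2$.

So $\mathcal A_1\times\dots\times\mathcal A_a$ has generic endomorphism algebra
$D^a$. Applying Lemma \ref{lem.spec} to it, we obtain $a$ pairwise
non-isogenous abelian varieties over $k$ that realize $(D,h)$. Since $a$ is
arbitrary, Theorem \ref{thm.main} is proved.

\section{Proof of Theorem \ref{thm.list}}

\subsection{Reduction to a question about slope data}
Apart from its provisos for $m=2$ and $m=3$, the list in Theorem
\ref{thm.list} consists of conditions that are necessary by Theorem
\ref{thm.main} and Lemma \ref{lem.odd}. We now assume these conditions. They
imply (a) and (b), so we must decide when there is a slope datum of rank $m$
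satisfying (c) and (d).

The choices above distinct places of $K_0$ are independent. When $v\ne\bar v$,
any $h_v$ satisfying (S1) and (S3) is allowed, and (S2) determines
$h_{\bar v}$. We call $v$ \emph{flexible} if there is an allowed $h_v$ whose
support has more than one element.

\begin{lemma}\label{lem.flex}
At every $v\mid p$ there is an allowed $h_v$. The place $v$ fails to be
flexible in exactly the following two cases:
\begin{itemize}
\item $v=\bar v$, $n_v=1$, $i_v=1/2$, and $m\le3$;
\item $v\ne\bar v$, $n_v=1$, $i_v\ne0$, and $m=2$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $v=\bar v$. Write $s=1/2+y/n_v$, with $|y|\le n_v/2$, and
put $c=n_v/2-i_v\in\frac12\Z/\Z$. Our assumptions ensure that $c=0$ when $m$ is
odd. The multiplicities must be symmetric in $y$, and the multiplicity of $y$
must kill $y+c$ in $\Q/\Z$. So we may always take $y=0$ with multiplicity $m$.

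If $c=1/2$, we may take $y=\pm1/2$, each with multiplicity $m/2$. If $c=0$ and
$n_v\ge2$, we may take $y=\pm1$ once each, and $y=0$ with multiplicity $m-2$.
If $c=0$ and $n_v=1$, then $i_v=1/2$, and any nonzero $y$ that occurs has
multiplicity at least $2$. So flexibility requires $m\ge4$. In that case we may
take $y=\pm1/2$ twice each, and $y=0$ with multiplicity $m-4$.

Now suppose that $v\ne\bar v$. Let $\theta\in[0,1)$ represent $i_v$, and write
$n_vs=\theta+y$, with $-\theta\le y\le n_v-\theta$. The multiplicity of $y$
must kill $y$ in $\Q/\Z$. Again we may take $y=0$ with multiplicity $m$. If
$n_v\ge2$ or $\theta=0$, we may use both $y=0$ and $y=1$. Otherwise $0$ is the
only integer in the interval, so $v$ is not flexible when $m=2$. However, the
interval contains at least one of $\pm1/2$. When $m\ge3$ we take that value
twice, and $y=0$ with multiplicity $m-2$.
\end{proof}

Condition (c) can be met if and only if some place is flexible. So the lemma
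proves Theorem \ref{thm.list} in types I--III. In type IV a place with
$v=\bar v$ has $n_v$ even, and so the lemma also proves the theorem in type IV
when $m\ge3$.

\subsection{Type IV with $m=2$}
When $v=\bar v$, we have $\sum_ssh_v(s)=1$ by (S2). So (d) cannot be met in
situation (2) of the theorem. Situation (3) is precisely the one in which no
place is flexible. We now assume that neither (2) nor (3) holds.

Suppose that $K_0$ has at least two places above $p$. Then neither (1) nor (4)
holds. Since every place with $v=\bar v$ is flexible, we can find a flexible
place $v$ and a place $v'\ne\bar v'$ lying above different places of $K_0$. We
use $v$ to meet (c). At $v'$ we may take any single slope $s$, with
multiplicity $2$, for which $2(n_{v'}s-i_{v'})=0$. There are at least two such
$s$ in $[0,1]$, and by choosing $s\ne1/2$ we meet (d).

Suppose finally that $K_0$ has just one place above $p$. The places of $K$
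above $p$ are then $v\ne\bar v$, and $n_v=e/2$. Let $\theta\in[0,1)$ represent
$i_v$. Conditions (c) and (d) together ask for two distinct numbers in
$(\theta+\Z)\cap[0,n_v]$ whose sum is not $n_v$. No such pair exists when
$n_v=1$, or when $n_v=2$ and $\theta=1/2$. These are situations (1) and (4). In
all other cases $\theta$ and $\theta+1$ will do. This completes the proof of
Theorem \ref{thm.list}.

\end{document}
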